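\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathscr{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Canonical foliations of rank two are non-dicritical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a foliation of rank two with canonical singularities on a normal complex variety of any dimension is non-dicritical. This settles the rank two case of a question of Cascini and Spicer, which was known in dimension three. More precisely, every non-invariant exceptional divisor is contracted to codimension two along rational curves tangent to the foliation. The proof uses neither reduction of singularities of foliations nor the Minimal Model Program.
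\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A singularity of a foliation can be mild in two ways. It is canonical when the discrepancies of the divisors above it are non-negative, and it is non-dicritical when, roughly speaking, the general leaf does not run into it. The first condition is numerical and the second is geometric. We show that in rank two the first implies the second.

\begin{mainthm}
Let $X$ be a normal complex variety and let $\F$ be a foliation of rank two on $X$ such that $K_\F$ is $\Q$-Cartier. Suppose that $\F$ has canonical singularities or, more generally, that every non-invariant prime divisor over $X$ has discrepancy greater than $-1$. Let $E$ be a non-invariant exceptional prime divisor over $X$. Then
\begin{enumerate}
\item the centre $c_X(E)$ has codimension two, and
\item the components of a general fibre of $E\to c_X(E)$ are rational curves tangent to the foliation.
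\end{enumerate}
In particular, $\F$ is non-dicritical.
\end{mainthm}

Here the \emph{discrepancy} $a(E,\F)$ is the coefficient of $E$ in $K_{\pi^{-1}\F}-\pi^*K_\F$, where $\pi$ is a birational morphism extracting $E$. Following Chang and Chen \cite{CC}, a foliation of corank $c$ is \emph{non-dicritical} if every exceptional divisor whose centre has dimension less than $c$ is invariant. We make no assumption on the singularities of $X$, on the tangent sheaf of $\F$, or on the algebraicity of the leaves.

Two consequences are immediate.

\begin{corA}
A dicritical log canonical foliation of rank two has a non-invariant exceptional divisor of discrepancy $-1$.
\end{corA}

\begin{corB}
Let $\pi\colon Y\to X$ be a proper birational morphism of normal varieties and let $\F$ be a foliation of rank two on $X$ with $K_\F$ $\Q$-Cartier. Suppose that $\mathscr G=\pi^{-1}\F$ is canonical and $-K_{\mathscr G}$ is $\pi$-nef. Then $\pi$ contracts each non-invariant exceptional divisor to codimension two, along rational curves tangent to $\mathscr G$.
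\end{corB}

\subsection*{Motivation}

Non-dicriticality controls the separatrices of a foliation, and it is a basic input of the Minimal Model Program for corank one foliations on threefolds \cite{CS21}. Cascini and Spicer ask whether canonical singularities are always non-dicritical \cite[Question 3.23]{CS26}. The answer was known to be positive for
\begin{itemize}
\item foliations of rank one (\cite[Corollary III.i.4]{MP}, \cite[Theorem 3.24]{CS26}),
\item foliations of rank two on threefolds \cite[Theorem 11.3]{CS21}, and
\item toroidal foliations \cite{CC}.
\end{itemize}
There is also a global counterpart for algebraic leaves: the algebraic part of a canonical foliation on a projective variety is induced by an almost holomorphic map \cite[Theorem 5.4]{CS23}.

In rank one, the proof rests on the linear part of a vector field. Belotto da Silva and Spicer \cite{BS} have characterised log canonicity by linear parts in higher rank, for locally free foliations on manifolds. In general, no such description is available. The proof for threefolds rests on Cano's reduction of singularities \cite{Cano} and on the Minimal Model Program. Our argument is local, and it also gives a new proof in dimension three. It does not settle the question in rank three or more, since we use that the leaves induced on a non-invariant divisor are curves.

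\subsection*{Key Examples}

Let $X=\mathbb A^3$ with coordinates $x,y,z$.

The regular foliation $\partial_x\wedge\partial_y$ is canonical. Blowing up the $z$-axis gives a non-invariant divisor of the kind described by the Main Theorem.

For $(x\partial_x+y\partial_y+z\partial_z)\wedge(y\partial_y+\sqrt2\,z\partial_z)$, blowing up the origin gives a non-invariant divisor on which the general leaf is transcendental. Its discrepancy is $-1$.

For $(x\partial_x+y\partial_y)\wedge\partial_z$, the blow-up with weights $(m,m,1)$ gives a non-invariant divisor over the origin for every $m\geq1$. All of these have discrepancy $0$. The failure of canonicity is seen in the limit $m\to\infty$, which is the blow-up of the $z$-axis and has discrepancy $-1$. Our main task is to construct such a limit in general.

\subsection*{Main Ideas}

We may assume that $\F$ is given by a Poisson bracket on a normal ring $R$. Suppose that $E$ is non-invariant and that its centre has codimension at least three.

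\begin{enumerate}[label=(\Roman*),itemsep=0.4em]
\item Wronskians along the leaves preserve $R$. This restricts the convex cones spanned by leading exponents of elements of $R$ (\S\ref{sec:wronskians}).
\item It follows that the leaves induced on $E$ are rational curves, and that they carry a natural effective boundary of degree less than two (\S\ref{subsec:algebraicity}, \S\ref{subsec:boundary}).
\item Because the centre is small, exactly one point of this boundary has coefficient at least one. We call it the \emph{exit} (\S\ref{subsec:exits}).
\item We expand $R$ in series along the leaves at the exit (\S\ref{sec:expansions}). Varying the weights of the two variables gives valuations $v_s$ for small $s>0$.
\item If $E$ minimises a certain non-negative integer, then the expansions converge for all $s>0$ (\S\ref{sec:continuation}). The limit $s\to\infty$ is a non-invariant divisor of discrepancy at most $-1$ (\S\ref{subsec:proof}).
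\end{enumerate}

Several ingredients have earlier models. Generalised Wronskians were applied to algebraicity of leaves by Etesse \cite{Etesse}, and proving algebraicity by counting jets goes back to \cite{BM,Bost}. The cones are those of Newton--Okounkov theory \cite{KK,LM}. Step (III) is a local analogue of the theorem of Araujo and Druel that the general log leaf of an algebraically integrable Fano foliation is not klt \cite{AD}. The series in Step (IV) are a variant of grid-based series \cite{vdH}.

\subsection*{Notation and Assumptions}

We work over $\C$. For a non-invariant divisor $E$ we put $A(E)=a(E,\F)+1$. The letter $C$ denotes a constant, which may change from line to line.

Throughout \S\S\ref{sec:wronskians}--\ref{sec:continuation}, $X=\Spec R$ is a normal affine variety of dimension $n$ with function field $K$, the foliation $\F$ has rank two, and $\mathscr O_X(-K_\F)$ is generated by a bivector $\eta$. We write $\{f,g\}=\eta(df,dg)$. Discrepancies are then integers, and we assume that
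\begin{equation}\tag{H}\label{H}
A(E)\geq1\quad\text{for every non-invariant prime divisor $E$ over $X$.}
\end{equation}

\section{Wronskians along the Leaves}\label{sec:wronskians}

We show that Wronskians of regular functions are regular (\S\ref{subsec:frames}) and derive an inequality for their leading exponents (\S\ref{subsec:semigroups}).

\subsection{Frames}\label{subsec:frames}

\begin{definition}
A \emph{frame} is a field $L\supseteq K$ with commuting $\C$-derivations $\delta_1,\delta_2$ and an element $\varphi\in L^\times$ such that
\[
\{f,g\}=\varphi^{-1}(\delta_1f\,\delta_2g-\delta_2f\,\delta_1g)\qquad(f,g\in K).
\]
For $d\geq1$ and $N=(d+1)(d+2)/2$, the \emph{Wronskian} of $f_1,\dots,f_N\in L$ is
\[
W_d(f_1,\dots,f_N)=\varphi^{-Nd/3}\det\bigl(\delta_1^a\delta_2^bf_i\bigr)_{a+b\leq d,\ 1\leq i\leq N}.
\]
\end{definition}

\begin{lemma}\label{lem:wronskian}
If $f_1,\dots,f_N\in R$, then $W_d(f_1,\dots,f_N)\in R$.
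\end{lemma}

\begin{proof}
At a codimension one point of $X$, choose a basis $\xi_1,\xi_2$ of $\F$ with $\eta=\xi_1\wedge\xi_2$. As derivations $K\to L$, we have $\delta_1\wedge\delta_2=\varphi\eta$. Hence $\delta_a=\sum_b m_{ab}\xi_b$ on $K$, for a matrix $m$ over $L$ of determinant $\varphi$. By the Leibniz rule and involutivity, the operators $\delta_1^a\delta_2^b$ on $K$ are obtained from the $\xi_1^a\xi_2^b$ by a block triangular matrix with diagonal blocks $\operatorname{Sym}^e m$, $0\leq e\leq d$. Its determinant is $\varphi^{Nd/3}$, because $\sum_{e\leq d}e(e+1)/2=Nd/3$. So $W_d=\det(\xi_1^a\xi_2^bf_i)$ lies in $K$ and is regular at the chosen point. We conclude by normality.
\end{proof}

Wronskians are multilinear over the constants of $\delta_1,\delta_2$. So if $\kk\subseteq L$ is a field of constants, the ring $\kk R\subseteq L$ is stable under Wronskians. It is also stable under the bracket.

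\subsection{Semigroups of Exponents}\label{subsec:semigroups}

In this subsection, $r\in\{2,3\}$ and $\Gamma\subseteq\Z^r$ is a semigroup generating a subgroup $\Lambda$ of finite index. We write $\operatorname{Con}\Gamma$ for its closed convex cone. A pair $m_1,m_2\in\Lambda$ is \emph{admissible} if its projections to the first two coordinates are linearly independent. A \emph{triangle} is a set
\[
\{\gamma+am_1+bm_2: a,b\in\Z_{\geq0},\ a+b\leq d\}
\]
with $m_1,m_2$ admissible. The sum of its $N$ points is $N\gamma+\frac{Nd}3(m_1+m_2)$.

\begin{definition}
For $\alpha\in\Z^r$, we say that $\Gamma$ is \emph{$\alpha$-closed} if it contains $N\gamma+\frac{Nd}{3}(m_1+m_2-\alpha)$ whenever it contains the triangle above.
\end{definition}

\begin{remark}\label{rem:closed}
Consider series in a totally ordered group of monomials. Suppose that each monomial has an exponent in $\Z^r$, additive under products, and that $\delta_a$ multiplies a term by the $a$-th coordinate of its exponent. Let the leading, i.e.\ smallest, terms of $f_1,\dots,f_N$ have exponents $\gamma^1,\dots,\gamma^N$ forming a triangle. Then $\det((\gamma^i_1)^a(\gamma^i_2)^b)\neq0$, because no non-zero polynomial of degree at most $d$ vanishes on $\{(a,b)\in\Z_{\geq0}^2:a+b\leq d\}$. So the leading exponent of $\det(\delta_1^a\delta_2^bf_i)$ is $\sum\gamma^i$. Consequently, the leading exponents of a ring stable under Wronskians form an $\alpha$-closed semigroup, where $\alpha$ is the leading exponent of $\varphi$.
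\end{remark}

We will use the approximation theorem \cite[Theorem 1.6]{KK}: in a closed strictly convex subcone of $\operatorname{Con}\Gamma$ meeting the boundary only at the origin, all but finitely many points of $\Lambda$ belong to $\Gamma$.

\begin{lemma}\label{lem:cone}
Let $\Gamma$ be $\alpha$-closed. Suppose that $\operatorname{Con}\Gamma$ has a unique supporting half-space $\{\lambda\geq0\}$ at a boundary point $p\neq0$. Then
\[
\lambda(\alpha)\leq|\lambda(m_1)|+|\lambda(m_2)|
\]
for every admissible pair. In particular:
\begin{enumerate}
\item Let $\Lambda=\Z^2$ and $\lambda(\gamma)=\pm(\gamma_2-\sigma\gamma_1)$. Then $\lambda(\alpha)\leq1/q$ if $\sigma$ is rational with denominator $q$, and $\lambda(\alpha)\leq0$ if $\sigma$ is irrational.
\item If $r=3$ and $\lambda$ depends on the third coordinate, then $\lambda(\alpha)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After changing signs, $\lambda(m_1),\lambda(m_2)\geq0$. Take a vector $\theta$ with $\lambda(\theta)>0$. The tangent cone at $p$ is $\{\lambda\geq0\}$. So for small rational $\epsilon>0$, the points $p+\epsilon\theta$ and $p+\epsilon(\theta+m_a)$ are interior to $\operatorname{Con}\Gamma$. Choose a rational point $p'$ near $p+\epsilon\theta$ such that $p'$ and $p'+\epsilon m_a$ are interior and $\lambda(p')\leq2\epsilon\lambda(\theta)$. For large and divisible $l$, the triangle with $\gamma=lp'$ and $d=l\epsilon$ lies in $\Gamma$, by the approximation theorem. As $\Gamma$ is $\alpha$-closed,
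\[
6\lambda(\theta)+\lambda(m_1+m_2-\alpha)\geq0.
\]
Now let $\lambda(\theta)$ tend to zero.

In (1) with $\sigma$ rational, take $\lambda(m_1)=0$ and $\lambda(m_2)=1/q$. If $\sigma$ is irrational, there are independent vectors on which $\lambda$ is arbitrarily small. In (2), Dirichlet's theorem gives vectors $(a,0,b)$ and $(0,a',b')$ of $\Lambda$, with $aa'\neq0$, on which $\lambda$ is arbitrarily small.
\end{proof}

When $r=2$, the supporting half-space at a non-zero boundary point is always unique.

\section{Non-invariant Divisors}\label{sec:divisors}

We show that the leaves induced on a non-invariant exceptional divisor are contracted algebraic curves (\S\ref{subsec:algebraicity}). We then attach a boundary to the generic leaf (\S\ref{subsec:boundary}) and find its exit (\S\ref{subsec:exits}).

In this section, $E$ is a non-invariant exceptional prime divisor over $X$, realised as a smooth divisor on a smooth variety projective over $X$. We put $v=\ord_E$ and $A=A(E)$. Let $\pp\subset R$ be the ideal of the centre and $k_0$ its residue field.

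\subsection{Leading Forms}

Choose a uniformiser $t\in K$ of $E$, and $z\in\mathscr O_E$ such that $dt,dz$ are independent on $\F$ at the generic point of $E$. Here $\mathscr O_E\subset K$ is the valuation ring. The dual basis $\xi_1,\xi_2$ of $\F$ consists of commuting vector fields, and $\eta$ is a unit times $t^{1-A}\xi_1\wedge\xi_2$. The kernel of $\xi_1$ is a coefficient field of the completion $\widehat K$. Thus
\[
\widehat K=\C(E)((t)),\qquad\xi_1=\partial_t,
\]
and $\xi_2$ acts on coefficients by a non-zero derivation of $\C(E)$. This derivation defines the rank one foliation $\F_E$ induced on $E$. Let $\kappa\subset\C(E)$ be its field of constants, which is algebraically closed in $\C(E)$.

The leading forms in $t$ of elements of $R$ span a graded ring $S=\bigoplus S_kt^k$, with $S_k\subset\C(E)$ and $S_0=R/\pp$. It has two standard properties.
\begin{enumerate}[label=(S\arabic*)]
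\item $S_k\neq0$ for $k\gg0$, and every element of $\C(E)$ is a ratio of two elements of some $S_k$.
\item $S_k\subseteq H^0(E,kD)$ for the divisor $D=(\operatorname{div}t-E)|_E$.
\end{enumerate}
The generic fibre of $E\to c_X(E)$ is projective over $k_0$. So (S2) holds, with a suitable divisor, on any smooth projective variety over an extension of $k_0$ which rationally dominates this fibre.

\subsection{Algebraicity of the Leaves}\label{subsec:algebraicity}

\begin{lemma}\label{lem:contracted}
We have $k_0\subseteq\kappa$.
\end{lemma}

\begin{proof}
Otherwise we can take $z\in R$. The derivation $\partial=\{\cdot,z\}$ preserves $R$ and is a unit times $t^{1-A}\partial_t$. If $v(g)=k>0$, then $\partial$ multiplies the leading form of $g$ by $k$ times a fixed form of degree $-A$. Since $A\geq1$ and $v\geq0$ on $R$, iteration shows that $A$ divides $v(g)$ for all non-zero $g\in R$. Moreover, if $g,g'\in R$ both have value $iA$, then $g/g'$ and $\partial^ig/\partial^ig'$ have the same residue, and the latter residue lies in $k_0$. Hence $\C(E)=k_0$, so $E$ is not exceptional.
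\end{proof}

\begin{proposition}\label{prop:algebraic}
The foliation $\F_E$ is algebraically integrable. Equivalently, $\kappa$ has transcendence degree $n-2$.
\end{proposition}

\begin{proof}
Let $P\in E$ be general, and arrange that $z(P)=0$. Complete $t,z$ to analytic coordinates at $P$ by first integrals $y_1,\dots,y_{n-2}$ of $\F$. By Lemma \ref{lem:contracted}, we may assume that $y_1,\dots,y_m$ restrict on $E$ to coordinates of the centre, where $m=\dim c_X(E)$. We use the frame $t\partial_t,z\partial_z$, for which $\varphi$ is a unit times $t^Az$.

Fix an integer $\omega\geq1$. Order the monomials $t^kz^iy^I$ first by $k$, then by $(I_1,\dots,I_m)$ lexicographically, then by $i+\omega(I_{m+1}+\dots+I_{n-2})$, and finally lexicographically. Let $\Gamma$ be the set of pairs $(k,i)$ occurring in leading monomials of elements of $R$. It generates $\Z^2$, since $t,z\in K$, and it is $(A,1)$-closed by Remark \ref{rem:closed}.

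Suppose that $f\in R$ has leading monomial $t^kz^iy^I$. The coefficient of $t^ky_1^{I_1}\cdots y_m^{I_m}$ in $f$ is a non-zero section of $\mathscr O(-kE)$ on the component through $P$ of the fibre of $E\to c_X(E)$. This component is smooth and projective, so the section has multiplicity at most $Ck$ at $P$. Hence $i\leq C\omega k$, and $\rho=\sup\{i/k:(k,i)\in\Gamma,\ k>0\}$ is finite. Lemma \ref{lem:cone}(1), applied to $\lambda(k,i)=\rho k-i$, gives $\rho A-1\leq1$. So $i\leq2k$ on $\Gamma$, whatever the value of $\omega$.

If an element of $S_k$ vanishes to finite order $i$ at $P$ along the leaf $\{t=y=0\}$, then $(k,i)\in\Gamma$ for $\omega>i$. Therefore the restriction of $S_k$ to this leaf has dimension at most $2k+1$. By (S1), a finite-dimensional subspace of some $S_k$ embeds a dense open subset of $E$ into a projective space, and we may assume that this subset contains $P$. The Zariski closure of the leaf has Hilbert function of linear growth, so it is a curve. Thus the general leaf is algebraic, and the family of leaves \cite[Lemma 3.2]{AD} provides $n-2$ independent rational first integrals.
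\end{proof}

\subsection{The Boundary of the Generic Leaf}\label{subsec:boundary}

Let $\kk$ be an algebraic closure of $\kappa$, and let $T$ be the smooth projective curve over $\kk$ with function field $\C(E)\otimes_\kappa\kk$. A point $w\in T$ with local parameter $u$ gives embeddings
\begin{equation}\label{eq:flag}
K\subset\kk(T)((t))\subset\kk((u))((t)),
\end{equation}
and a frame $t\partial_t,u\partial_u,\varphi_w$. Write $\nu_w(f)=(v(f),w(f))$ for the lexicographic leading exponent of $f$. Then $\nu_w(K^\times)=\Z^2$. Put $\alpha_w=\nu_w(\varphi_w)=(A,A_w)$ and
\[
j_w(f)=\det(\alpha_w,\nu_w(f))=A\,w(f)-A_w\,v(f).
\]
If $\psi t^A$ is the leading form of $\varphi_w$, then the $1$-form $\psi\,du/u$ on $T$ does not depend on $w$ or $u$, and its divisor is $\sum(A_w-1)w$. Hence
\begin{equation}\label{eq:sum}
\sum_{w\in T}\bigl(j_w(f)+v(f)\bigr)=(2-2g(T))\,v(f).
\end{equation}
Define
\[
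\sigma_w=\inf_{0\neq f\in\pp}\frac{w(f)}{v(f)},\qquad
b_w=1-A_w+A\sigma_w=1+\inf_{0\neq f\in\pp}\frac{j_w(f)}{v(f)}.
\]
These numbers are finite by (S2). Elements of $R\setminus\pp$ have $\nu_w=0$, by Lemma \ref{lem:contracted}. We may \emph{rescale} $t$ to $ct$ with $c\in\kk(T)^\times$. This subtracts $\ord_wc$ from $\sigma_w$ and leaves $j_w$ and $b_w$ unchanged.

\begin{lemma}\label{lem:boundary}
For each $w$, either $b_w\geq1$, or $\sigma_w$ is rational with denominator $q$ and $b_w=1-1/q$. Almost all $b_w$ and $\sigma_w$ vanish, $T\cong\PP^1$, and $\sum b_w<2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cone}(1) to $\nu_w(R\setminus0)$ and $\lambda(\gamma)=\gamma_2-\sigma_w\gamma_1$. We have $\lambda(\alpha_w)=1-b_w$. If this is positive, then $\sigma_w$ is rational, and $1-b_w$ is a positive multiple of $1/q$ not exceeding $1/q$. This proves the first assertion.

For non-zero $f\in\pp$, we get $0\leq b_w\leq1+j_w(f)/v(f)$. The right-hand side vanishes for almost all $w$, and its sum is $2-2g(T)$. By (S1), we can choose $f,f'\in\pp$ of equal value whose ratio is non-constant on $T$. Then the upper bound is strict at the zeros of this ratio $f/f'$. So $0\leq\sum b_w<2-2g(T)$. Finally, $\sigma_w=0$ whenever $b_w=0$ and $A_w=1$.
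\end{proof}

\begin{definition}
A point $w\in T$ is an \emph{exit} of $E$ if $b_w\geq1$, that is, if $j_w(f)\geq0$ for all non-zero $f\in R$.
\end{definition}

By Lemma \ref{lem:boundary}, there is at most one exit.

\subsection{Existence of an Exit}\label{subsec:exits}

\begin{proposition}\label{prop:exit}
If $c_X(E)$ has codimension at least three, then $E$ has an exit.
\end{proposition}

\begin{proof}
Suppose that $b_w<1$ for all $w$. Each non-zero $b_w$ is at least $1/2$, so there are at most three of them. Put $\ell=-\sum\sigma_w$. Then $A\ell=2-\sum b_w$, and
\begin{equation}\label{eq:position}
\frac{A_w}{A}-\sigma_w=\frac{1-b_w}{A},\qquad
\sigma_w+\ell-\frac{A_w}{A}=\frac1A\Bigl(1-\sum_{w'\neq w}b_{w'}\Bigr).
\end{equation}

By the codimension assumption, $\kappa$ is transcendental over $k_0$. Choose an algebraically closed field $k_1$ with $k_0\subseteq k_1\subset\kk$, over which $\kk$ has transcendence degree one. Let $Z$ be a smooth projective curve over $k_1$ with $\kappa\subseteq k_1(Z)\subset\kk$. We take $k_1(Z)$ large enough that a coordinate $u$ on $T$, and the finitely many functions used to set up each case below, are defined over it. Then $S_k\subseteq H^0(Z\times\PP^1,kD)$ for some divisor $D$.

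Let $p\in Z$ have local parameter $\pi$, and let $u_0\in\PP^1(k_1)$. For non-zero $f\in k_1(Z)(u)$, let $\ord_pf$ be its order along $\{p\}\times\PP^1$, and let $\bar f\in k_1(u)$ be the restriction of $\pi^{-\ord_pf}f$ to this fibre. Give $ft^k$ the exponent
\begin{equation}\label{eq:three}
(k,\ \ord_{u_0}\bar f,\ \ord_pf)\in\Z^3.
\end{equation}
Replacing $\varphi_{u_0}$ by its leading form defines Wronskians of homogeneous elements. For elements of $S$, such a Wronskian is either zero or the leading form of a Wronskian in $R$. So the span of $S$ over any subring of $k_1(Z)$ is stable under these Wronskians, and Remark \ref{rem:closed} applies to its exponents \eqref{eq:three}. For the spans used below, these exponents generate a subgroup of finite index, by (S1).

\emph{Case 1: at most two $b_w$ are non-zero.} Choose $w$ with $\sum_{w'\neq w}b_{w'}<1$, and place it at $u=0$. By \eqref{eq:position}, $x_0=A_w/A$ lies in $(\sigma_w,\sigma_w+\ell)$. By Lemma \ref{lem:series}, there are homogeneous $f_-,f_+\in\kk S$ with
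\[
w(f_-)/\deg f_-<x_0<w(f_+)/\deg f_+.
\]
Write them as combinations of elements of $S$ with coefficients in $k_1(Z)$. Take $u_0=0$ and $p$ general. Evaluating the coefficients at $p$ gives elements of $k_1S$ with exponents $(\deg f_\pm,w(f_\pm),0)$.

Let $\Gamma$ be the semigroup of exponents of $k_1S$. As $p$ is general, $\Gamma$ is $(A,A_w,0)$-closed and its third coordinate is non-negative. The slice $\{k=1\}$ of $\operatorname{Con}\Gamma$ is a Newton--Okounkov body on $Z\times\PP^1$. It is therefore compact \cite[\S1]{LM}, and it has non-empty interior. Its upper boundary is the graph of a concave function $G$, which is positive in the interior of its domain. In particular, $G(x_0)>0$. Let $\tau$ be the tangent line of $G$ at an interior point of differentiability. Lemma \ref{lem:cone}(2) gives $\tau(x_0)\leq0$. This contradicts $\tau\geq G$.

\emph{Case 2: exactly three $b_w$ are non-zero.} Place these points at $0,1,\infty$. At all other points $\sigma_w$ is an integer. After rescaling $t$, we have $\sigma_w=0$, and hence $A_w=1$, at those points. After a further rescaling by a constant, the $1$-form of \S\ref{subsec:boundary} is $u^a(u-1)^b\,du$. So for all $p$ and $u_0$, the leading form of $\varphi_{u_0}$ has exponent $(A,A_{u_0},0)$. By \eqref{eq:position},
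\begin{equation}\label{eq:right}
A_{u_0}/A\geq\sigma_{u_0}+\ell.
\end{equation}

Fix $p$, and let $\mu$ be the infimum of $\ord_p(f)/k$ over non-zero $f\in S_k$ with $k>0$. It is finite by (S2). We claim that $\mu\geq0$.

Suppose that $\mu<0$. For $s\in(\mu,\infty]$ and $k>0$, put
\[
V^s_k=\{\bar f: 0\neq f\in\mathscr O_{Z,p}S_k,\ \ord_pf\leq sk\}\cup\{0\}.
\]
This is a $k_1$-vector space, since orders can be equalised by powers of $\pi$. With $V_0^s=k_1$, these spaces form a graded algebra $V^s$. Elements of $V_k^s$ have order at least $k\sigma_{u_0}$ at each $u_0$, because $\sum\sigma_ww$ is supported on $\{0,1,\infty\}$.

Reduction modulo $\pi$ preserves dimension, so $\dim V_k^\infty=\dim_\kk\kk S_k=\ell k+o(k)$ by Lemma \ref{lem:series}. By the same lemma, $V^\infty$ is birational, and its normalised orders at $u_0$ are dense in $[\sigma_{u_0},\sigma_{u_0}+\ell]$. For finite $s>\mu$, choose a homogeneous $f\in S$ with $\ord_pf<s\deg f$. For fixed $k$ and large $l$, we have $\bar f^{\,l}V_k^\infty\subset V^s$. Hence $V^s$ is birational and non-zero in all large degrees.

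Fix $u_0$, and consider the slice $\{k=1\}$ of the cone of exponents of $\mathscr O_{Z,p}S$. Its lower boundary is the graph of a convex function $G$ on $(\sigma_{u_0},\sigma_{u_0}+\ell)$ with infimum $\mu$. At a point of differentiability, Lemma \ref{lem:cone}(2) gives
\[
G(x)+G'(x)(A_{u_0}/A-x)\geq0.
\]
By \eqref{eq:right}, $G$ is strictly increasing wherever it is negative. Hence $G(x)\to\mu$ as $x\downarrow\sigma_{u_0}$. By the approximation theorem, the normalised orders of $V^s$ at $u_0$ therefore have infimum $\sigma_{u_0}$, for every $s>\mu$.

This holds for all $u_0$. By Lemma \ref{lem:series}, the normalised orders of $V^s$ at $u_0$ are then dense in the whole interval. Thus $G\leq s$ for every $s>\mu$, and $G$ is the negative constant $\mu$. This contradicts strict monotonicity and proves the claim.

Each element of $S_k$ is a polynomial in $u$ over $k_1(Z)$, divided by a power of $u(u-1)$. By the claim, its coefficients are regular at every $p\in Z$, so they lie in $k_1$. By (S1), $\C(E)\subseteq k_1(u)$. Hence $\kappa\subseteq k_1$, a contradiction.
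\end{proof}

\section{Expansions along the Leaves}\label{sec:expansions}

We define charts (\S\ref{subsec:charts}), bound the supports and coefficients of expansions (\S\ref{subsec:tame}), and recover divisors from charts (\S\ref{subsec:recover}).

In this section, $\kk$ is an algebraically closed field of transcendence degree $n-2$ over $\C$, and $\Z^2$ carries a total group order.

\subsection{Charts}\label{subsec:charts}

Let $H$ be the Hahn field of series $\sum c_\gamma\chi^\gamma$ over $\kk$ with well-ordered support in $\Z^2$. A \emph{monomial} is a single non-zero term $c\chi^\gamma$. Put $\delta_a(c\chi^\gamma)=\gamma_ac\chi^\gamma$, and let a basis $\partial_1,\dots,\partial_{n-2}$ of the derivations of $\kk/\C$ act on coefficients. The infinite sums below are defined by Neumann's lemma \cite{Neumann}: a well-ordered set of positive elements generates a well-ordered monoid, in which each element has finitely many decompositions.

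A \emph{change of coordinates} is a substitution
\[
\chi^\gamma\longmapsto\chi^\gamma(1+h_1)^{\gamma_1}(1+h_2)^{\gamma_2},
\]
where $h_1,h_2\in H$ have positive supports. It is a $\kk$-automorphism of $H$ which preserves leading terms. Its inverse has the same form, with series supported in the monoid generated by the supports of $h_1,h_2$. Two series with independent leading exponents can be made monomials by a change of coordinates.

\begin{definition}
A \emph{chart} is a $\C$-embedding $\iota\colon K\to H$ for which $\delta_1,\delta_2$ and some $\varphi\in H$ form a frame. It is \emph{non-degenerate} if $\delta_1,\delta_2,\partial_1,\dots,\partial_{n-2}$ restrict to linearly independent derivations $K\to H$. It is \emph{full} if there are $z_1,z_2\in K$ with independent leading exponents, and $y_1,\dots,y_{n-2}\in K$ with leading exponent zero and algebraically independent leading coefficients $\bar y_i$.
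\end{definition}

A change of coordinates takes charts to charts and preserves the leading term of $\varphi$. A full chart is non-degenerate. Indeed, the matrix of the $n$ derivations on $\log z_a$ and $y_i$ has non-negative supports, and its constant term is block triangular and invertible. The charts \eqref{eq:flag} are full.

\subsection{Tame Series}\label{subsec:tame}

Here we also allow exponents in $\Q^2$. For a $\C$-subspace $V\subset\kk$, let $V^m$ be the span of products of $m$ elements of $V$.

\begin{definition}
A series $\sum c_\gamma\chi^\gamma$ is \emph{small} if there exist
\begin{itemize}
\item a monoid $\Pi$ generated by finitely many positive vectors,
\item a linear form $\hgt$ with positive integer values on $\Pi\setminus0$, and
\item a finite-dimensional $\C$-subspace $V\subset\kk$ containing $1$,
\end{itemize}
such that the support lies in $\Pi\setminus0$ and $c_\gamma\in V^{\hgt\gamma}$. A series is \emph{tame} if it is zero or a monomial times $1+h$ with $h$ small.
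\end{definition}

Equivalently, a small series has the form $F(X_1,\dots,X_m)$, where $F$ is a power series over $\C$ without constant term, and the $X_i$ are monomials of positive exponent. To pass to this form, use the monomials $c\chi^\gamma$ with $\gamma$ a generator of $\Pi$ and $c$ in a basis of $V^{\hgt\gamma}$.

\begin{lemma}\label{lem:tame}
The tame series form an algebraically closed field $\mathcal T$. A change of coordinates with small $h_1,h_2$ preserves $\mathcal T$, and so does its inverse.
\end{lemma}

\begin{proof}
Small series are stable under multiplication by $\kk$, and under substitution into power series over $\C$ without constant term. Let $h=F(X_1,\dots,X_m)\neq0$ be small, with leading term $c\chi^\gamma$. The products $X^I$ of exponent greater than $\gamma$ span a monomial ideal, which has finitely many generators $X^J$. Using the $X^J/c\chi^\gamma$ as additional variables shows that $h$ is tame. It follows that $\mathcal T$ is a field.

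An equation $\zeta=h_0+h_1\zeta+\sum_{i=2}^ma_i\zeta^i$, with $h_0,h_1$ small and $a_i$ tame of non-negative leading exponent, has a small solution. This solution is $h_0$ times a universal power series in $h_1$ and the $a_ih_0^{i-1}$. So $\mathcal T$ is henselian. Its value group is divisible and its residue field is algebraically closed of characteristic zero. Hence $\mathcal T$ is algebraically closed.

Finally, choose the $X_i$ so that they express $h_1$, $h_2$ and a given small series. The change of coordinates is then induced by an automorphism of $\C[[X_1,\dots,X_m]]$ which multiplies each variable by a unit with constant term $1$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:eisenstein}
Let $\iota$ be a full chart in which $z_1,z_2$ are monomials. Then $\iota(K)\subset\mathcal T$.
\end{lemma}

\begin{proof}
Multiplying the $\chi^\gamma$ by a character with values in $\kk^\times$ preserves supports and tameness. So we may assume that $z_1,z_2$ have coefficient $1$. The $\delta_a$ preserve $K$. Indeed, they are $\Q$-linear combinations of
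\[
z_1\{\cdot,z_2\}/\{z_1,z_2\}\quad\text{and}\quad z_2\{z_1,\cdot\}/\{z_1,z_2\}.
\]
Put $g_{ai}=\delta_ay_i\in K$ and $\epsilon_i=\iota(y_i)-\bar y_i$, and take $\partial_i=\partial/\partial\bar y_i$. The Taylor homomorphism
\[
\Theta(h)=\sum_I\partial^Ih\cdot\epsilon^I/I!
\]
preserves leading terms, fixes $\iota(z_a)$, and sends $\bar y_i$ to $\iota(y_i)$. The field $\Theta(\mathcal T)$ is algebraically closed, and $K$ is algebraic over $\C(y,z)$. So $\iota=\Theta\circ\iota_0$ for an embedding $\iota_0\colon K\to\mathcal T$. We obtain
\begin{equation}\label{eq:recursion}
\delta_a\epsilon_i=\sum_I\partial^I\iota_0(g_{ai})\cdot\epsilon^I/I!.
\end{equation}

The series $\iota_0(g_{ai})$ are tame with positive support, hence small. Choose common data $\Pi,\hgt,V$ for them. Any finite subset of $\kk$ lies in a finitely generated algebra stable under the $\partial_i$. So, after enlarging $V$, we have $\partial_iV\subseteq V^2$, and therefore $\partial_iV^m\subseteq V^{m+1}$.

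Equation \eqref{eq:recursion} expresses the coefficient of $\chi^\gamma$ in $\epsilon_i$ through coefficients at smaller exponents. By induction on the well-ordered supports, the $\epsilon_i$ are supported in $\Pi\setminus0$, and their coefficients at $\gamma$ lie in $V^{2\hgt\gamma-1}$. Indeed, a decomposition $\gamma=\gamma^0+\gamma^1+\dots+\gamma^{|I|}$ contributes an element of $V^m$, where
\[
m=\hgt\gamma^0+|I|+\sum_{l\geq1}(2\hgt\gamma^l-1)\leq2\hgt\gamma-1.
\]
The same count shows that $\Theta(\mathcal T)\subseteq\mathcal T$.
\end{proof}

\begin{remark}\label{rem:support}
The proof shows that the support of $\iota(x)$ lies in the sum of the support of $\iota_0(x)$ and the monoid generated by the supports of the $\iota_0(g_{ai})$. Moreover, $\iota_0(x)$ is a root of the minimal polynomial of $x$ over $\C(y,z)$, with $y_i,z_a$ replaced by their leading terms.
\end{remark}

\subsection{Divisors from Charts}\label{subsec:recover}

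\begin{lemma}\label{lem:divisor}
Let $K\subset\kk((u))((t))$ be a non-degenerate chart. Suppose that $\ord_t$ is non-negative on $R$ and non-trivial on $K$. Then $\ord_t|_K=e\ord_E$ for an integer $e\geq1$ and a non-invariant prime divisor $E$ over $X$, and $eA(E)\leq\ord_t\varphi$.
\end{lemma}

\begin{proof}
Let $\pi\in K$ be a uniformiser, and let $y_1,\dots,y_m\in K$ lift a transcendence basis of the residue field. The completion of $K$ has a coefficient field algebraic over $\C(y)$. So a continuous derivation on it is determined by its values on $\pi$ and the $y_i$. The $n$ derivations of the chart are continuous and independent, hence $m\geq n-1$. Thus the valuation is divisorial \cite[Lemma 2.45]{KM}.

Let $\xi_1,\xi_2$ be a basis of the intersection of $\F$ with the free $\mathscr O_E$-module of derivations logarithmic along $E$. This intersection is a direct summand. The derivations $t\partial_t$ and $u\partial_u$ take $\log\pi$ and the $y_i$ into $\kk((u))[[t]]$. So on $K$ they are combinations of $\xi_1,\xi_2$ with coefficients in that ring.

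Modulo $t$, the derivation $t\partial_t$ is non-zero on $\log\pi$ and kills $\C(E)$. If $E$ were invariant, then $\xi_1,\xi_2$ would be a basis of $\F$ and would induce independent derivations of $\C(E)$, which is impossible. So $E$ is non-invariant, and $\xi_1\wedge\xi_2$ is a unit times $\pi^{A(E)}\eta$. Comparing with $t\partial_t\wedge u\partial_u=\pm\varphi\eta$ gives the inequality.
\end{proof}

\section{Continuation through the Exits}\label{sec:continuation}

We fix a chart in normal form (\S\ref{subsec:normal}). We then show that its expansions continue to converge past rational weights (\S\ref{subsec:rational}) and past irrational weights (\S\ref{subsec:irrational}).

In this section, we suppose that some non-invariant divisor over $X$ has centre of codimension at least three. Consider all pairs $(E,f)$, where $E$ is such a divisor and $0\neq f\in R$ vanishes on its centre. If $w$ is the exit of $E$, then $j_w(f)$ is a non-negative integer. We fix a pair $(E_0,f)$ for which this integer takes its least value $j_0$. Let $w_0$ be the exit of $E_0$, and let $\pp$ be the ideal of its centre.

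Use the full chart \eqref{eq:flag} at $w_0$. Put $\alpha=\alpha_{w_0}$ and $\beta=\nu_{w_0}(f)$. Define linear forms on $\Z^2$ by
\[
j(\gamma)=\det(\alpha,\gamma),\qquad v_s(\gamma)=\gamma_1+s\,j(\gamma)\quad(s\geq0).
\]
Then $j(\beta)=j_0$ and $v_s(\alpha)=A(E_0)>0$. A vector is lexicographically positive exactly when $v_s$ is positive on it for small $s>0$. We will use the following observation:
\begin{equation}\label{eq:line}
\text{if $\gamma\in\Q\beta-\alpha$ and $v_{s'}(\gamma)>0$, then $v_s(\gamma)>0$ for all $s\geq s'$.}
\end{equation}
Indeed, $\gamma=k\beta-\alpha$ with $k>0$, so $j(\gamma)=kj_0\geq0$.

\subsection{The Normal Chart}\label{subsec:normal}

A chart is \emph{normal} if $f$ is a monomial of exponent $\beta$ and $\varphi=c\chi^\alpha(1+\rho)$, where $\rho$ has positive support contained in the line $\Q\beta-\alpha$.

Put $\theta(\gamma)=\det(\gamma,\beta)$, and let $\delta$ be the derivation $\chi^\gamma\mapsto\theta(\gamma)\chi^\gamma$. Note that $\theta(\alpha)=j_0$. A change of coordinates fixing $\chi^\beta$ has the form $\Phi(\chi^\gamma)=\chi^\gamma e^{\theta(\gamma)\zeta}$, where $\zeta$ has positive support. It replaces $\varphi$ by $\varphi'=\Phi(\varphi)(1+\delta\zeta)$. If $\varphi$ has the normal shape, then $\chi^\alpha\rho$ is fixed by $\Phi$ and killed by $\delta$. The relation between $\varphi$ and $\varphi'$ is then equivalent to
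\begin{equation}\label{eq:normal}
\delta(c\chi^\alpha\Psi)=\varphi'-\varphi,\qquad\text{where}\quad
\Psi=\frac{e^{j_0\zeta}-1}{j_0}+\rho\zeta.
\end{equation}
For $j_0=0$, the fraction stands for $\zeta$. By the implicit function theorem, $\zeta$ is a universal power series in $\Psi$ and $\rho$, without constant term.

\begin{lemma}\label{lem:normal}
After a change of coordinates, the chart at $w_0$ is normal and takes tame values.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:eisenstein} and \ref{lem:tame}, we can reach a chart $\iota'$ with tame values in which $f$ is a monomial. Its element $\varphi'$ is tame, with leading term $c\chi^\alpha$. Let $\varphi$ be the sum of $c\chi^\alpha$ and the other terms of $\varphi'$ on the line $\Q\beta$. Dividing each term of $\varphi'-\varphi$ by the value of $\theta$ on its exponent solves \eqref{eq:normal} with a small $\Psi$. The corresponding $\zeta$ is small, and $\Phi^{-1}\iota'$ is the required chart.
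\end{proof}

From now on, $\iota$ denotes this chart, and we regard each $\iota(x)$, $x\in R$, as a fixed formal series. A series \emph{converges at $s$} if, for every $C$, only finitely many of its exponents satisfy $v_s\leq C$. We say that $R$ converges on an interval if every $\iota(x)$ does. It suffices to check this on generators of $R$. On an open interval of convergence,
\[
v_s(x)=\min\{v_s(\gamma):\gamma\text{ is an exponent of }\iota(x)\}
\]
is a valuation. For $x\neq0$, it is a concave piecewise affine function of $s$. Its slopes are integers $j(\gamma)$, and its breaks are rational and locally finite.

For $s>0$, let $<_s$ be the lexicographic order with respect to $(v_s,-j)$. Whenever the supports of all $\iota(x)$, $x\in R$, are well-ordered for $<_s$, these series define a non-degenerate chart for that order. Indeed, sums, products, the frame identity and a non-zero Jacobian determinant are computed on $R$ by the same finite sums of coefficients in either order. This chart is normal by \eqref{eq:line}.

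For $0<s'\leq s$, consider monoids generated by finitely many vectors which are positive both for $<_{s'}$ and for $v_s$. Let $\mm$ be the set of series without constant term supported in such a monoid. Let $\mathcal O$ be the ring generated by $\mm$ and all monomials. Each element of $\mathcal O$ converges in a neighbourhood of $s$.

\begin{lemma}\label{lem:extension}
Suppose that $\iota$ defines a chart for $<_{s'}$. Suppose that, after a change of coordinates $\Phi$, the ring $R$ maps into $\mathcal O$, and both $f$ and the new element $\varphi'$ are monomials times elements of $1+\mm$. Then $\iota(R)\subset\mathcal O$. Moreover, for $x\in R$, the series $\iota(x)$ and $\Phi\iota(x)$ have the same terms of least $v_s$-value.
\end{lemma}

\begin{proof}
A change of coordinates with $h_1,h_2\in\mm$ preserves $\mathcal O$ and the terms of least $v_s$-value, and so does its inverse. It suffices to show that $\Phi$ is of this kind. Composing with such a change, we may assume that $f$ is again a monomial. Then \eqref{eq:normal} applies.

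The support of $\Psi$ is positive for $<_{s'}$. By \eqref{eq:normal}, it lies in the union of the support of $\varphi'/\chi^\alpha$ and the line $\Q\beta-\alpha$. The positive lattice points of that line lie in the monoid generated by the least of them and the primitive vector in the direction of $\beta$. By \eqref{eq:line}, $v_s$ is positive on these two generators. Hence $\Psi,\rho\in\mm$, and so $\zeta\in\mm$.
\end{proof}

\subsection{Rational Weights}\label{subsec:rational}

\begin{proposition}\label{prop:rational}
Let $s>0$ be rational. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $R$ converges on $(0,s)$,
\item $\lim_{s'\uparrow s}v_{s'}$ is non-negative on $R$ and positive on $\pp$, and
\item just to the left of $s$, either some element of $R$ has positive slope, or none has negative slope.
\end{enumerate}
Then $R$ converges in a neighbourhood of $s$. All non-zero elements of $R$ have non-negative right slope at $s$, and some element has positive right slope.
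\end{proposition}

\begin{proof}
\emph{Step 1: the divisor at $s$.} Choose a basis $t_1,u_1$ of the group of monomials $\chi^\gamma$ with $v_s(t_1)>0$, $v_s(u_1)=0$ and $j(u_1)<0$. By (a) and (b), $\iota(R)\subset\kk((u_1))[[t_1]]$. So we have a chart for $<_s$, and the left slope of $x$ at $s$ is the value of $j$ on its leading exponent. Lemma \ref{lem:divisor} gives a non-invariant divisor $E$. Its centre lies in that of $E_0$, so $E$ has an exit $w_+$. We use the notation of \S\ref{sec:divisors} for $E$.

The chart extends continuously to $\widehat K=\C(E)((t))$. It maps the constants $\kappa$ into $\kk$, which is an algebraic closure of $\kappa$ by Proposition \ref{prop:algebraic}. So the chart extends to $\kk(T)((t))$. The induced embedding $\kk(T)\subset\kk((u_1))$ determines a point $w_-\in T$. Leading exponents in the chart are given by $M\nu_{w_-}$, for an integer matrix $M$ with non-zero determinant.

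The logarithmic Jacobian of $t$ and a local parameter at $w_-$ has leading term $\det M$. Hence $M\alpha_{w_-}=\alpha$, and $j\circ M\nu_{w_-}=(\det M)j_{w_-}$. Evaluating on a local parameter shows that $\det M<0$. Put $e=-\det M\geq1$. Then
\begin{equation}\label{eq:left}
\text{the left slope of $x$ at $s$ is }-e\,j_{w_-}(x).
\end{equation}
The function $j_{w_-}$ is not identically zero on $R\setminus0$. So by (c) it takes a negative value, and $w_-\neq w_+$.

\emph{Step 2: the other points of $T$.} Formula \eqref{eq:sum} reads
\[
j_{w_-}(f)+j_{w_+}(f)+\sum_{w\neq w_\pm}\bigl(j_w(f)+v(f)\bigr)=0.
\]
The first term is $-j_0/e\geq-j_0$, by \eqref{eq:left}. The second is at least $j_0$, by minimality. Each remaining term is at least $b_wv(f)\geq0$. Therefore $b_w=0$ and $w(f)=\sigma_wv(f)$ for all $w\neq w_\pm$.

Let $u$ be a coordinate on $T$ with its zero at $w_-$ and its pole at $w_+$. For $w\neq w_\pm$, the number $\sigma_w$ is an integer, and we rescale $t$ to make it zero. Then $A_w=1$ and $w(f)=0$ at these points. Thus the leading forms of $f$ and $\varphi_{w_-}$ are monomials in $t,u$.

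\emph{Step 3: absence of poles.} Let $R'=\kk R\subset\kk(T)((t))$, and let $S'$ be its ring of leading forms. Because of cancellations, $S'$ may be larger than $\kk S$. We claim that
\[
S'\subseteq\kk[t^{\pm1},u^{\pm1}].
\]
Fix $w\neq w_\pm$. By Lemma \ref{lem:eisenstein}, after a change of coordinates at $w$, the generators of $R$ are supported in a monoid generated by finitely many lexicographically positive vectors. So is all of $R'$. Hence $w\geq-Cv$ on $R'\setminus0$, and the infimum $\sigma'_w$ of $w/v$ over elements of $R'$ of positive value is finite. As $R'$ is stable under Wronskians, Lemma \ref{lem:cone}(1) gives $A_w-A\sigma'_w\leq1$. Since $A_w=1$, we get $\sigma'_w\geq0$. This proves the claim.

\emph{Step 4: Laurent expansions.} Let $\bar f$ be the leading form of $f$, and let $G=S'[1/\bar f]$. The leading part of $\{\cdot,f\}$ is a derivation of $G$ which kills $\bar f$. By Step 2, it is a nowhere vanishing vector field on $\Spec\kk[t^{\pm1},u^{\pm1}]$. By (S1) and Lemma \ref{lem:conductor}, there is a monomial $F$ with $F,Ft,Fu\in G$. Lift these to $F_0,F_1,F_2\in R'[1/f]$, and put
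\[
\tilde t=F_1/F_0,\qquad\tilde u=F_2/F_0,\qquad R''=R'[1/(fF_0F_1F_2)].
\]
The ring $R''$ contains $\tilde t^{\pm1}$ and $\tilde u^{\pm1}$, and all its leading forms are Laurent polynomials. Successive subtraction of leading forms gives
\[
R''\subset\kk[\tilde u^{\pm1}]((\tilde t)).
\]
The right-hand ring also contains $\tilde\varphi=\tilde t\tilde u/\{\tilde t,\tilde u\}$, because $\{\tilde t,\tilde u\}\in R''$ has a monomial leading form.

By Lemmas \ref{lem:eisenstein} and \ref{lem:tame}, these expansions are tame both at $w_-$, in the variables $\tilde t,\tilde u$, and at $w_+$, in the variables $\tilde t,\tilde u^{-1}$. So the terms $\tilde t^k\tilde u^i$ of a given element of $R$, or of $\tilde\varphi$, satisfy $|i|\leq Ck+C$.

Return to the chart for $<_s$, and change coordinates so that $\tilde t,\tilde u$ become monomials. We have $v_s(\tilde t)>0$ and $v_s(\tilde u)=0$, and the new element $\varphi'$ is a constant multiple of $\tilde\varphi$. So Lemma \ref{lem:extension} applies with $s'=s$, and $R$ converges near $s$.

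By the same lemma, the terms of $\iota(x)$ of least $v_s$-value are given by the leading form of $x$ at $E$. On $\tilde t^k\tilde u^i$, the form $j$ takes the value $-e(Ai-A_{w_-}k)$. The largest $i$ in the leading form is $-w_+(x)$. Also $A_{w_+}=-A_{w_-}$, since $\sum(A_w-1)=-2$. So the right slope of $x$ at $s$ is $e\,j_{w_+}(x)$. This is non-negative because $w_+$ is an exit, and it is not identically zero.
\end{proof}

\subsection{Irrational Weights}\label{subsec:irrational}

\begin{proposition}\label{prop:irrational}
Let $s>0$ be irrational. Suppose that $R$ converges on $(0,s)$ and that all slopes on this interval are non-negative. Then the conclusions of Proposition \ref{prop:rational} hold at $s$.
\end{proposition}

\begin{proof}
The slopes of a non-zero $x\in R$ are non-negative integers and do not increase. So the leading term of $\iota(x)$ for $<_{s'}$ is independent of $s'$, once $s'<s$ is close enough to $s$. Call it the \emph{stable term} of $x$. The exponents of stable terms, ordered by $v_s$, define a valuation of $K$. Let its value group have rank $r\leq2$. Its residue field $\kappa_0$ is a subfield of $\kk$, of transcendence degree $m\leq n-2$.

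\emph{Step 1: $r=2$ and $m=n-2$.} Fix generators of $R$, and let $R_d$ be the span of their products of degree at most $d$. Then $\dim R_d$ grows like $d^n$. For non-zero $x\in R_d$, we have $|\nu_{w_0}(x)|\leq Cd$. This is the usual bound for the orders of a section along a flag on a projective model \cite[\S1]{LM}. If $\gamma$ is the stable exponent of $x$, concavity gives
\[
0\leq j(\gamma)\leq j(\nu_{w_0}(x)),\qquad 0\leq v_s(\gamma)\leq v_s(\nu_{w_0}(x)).
\]
So $|\gamma|\leq Cd$, and $O(d^r)$ stable exponents occur in $R_d$.

The stable coefficients of elements of $R_d$ with stable exponent $\gamma$, together with zero, form a $\C$-vector space $V_\gamma$. We have $\dim R_d=\sum\dim V_\gamma$. By Lemma \ref{lem:normal}, each generator of $R$ is a constant plus a small series. Hence $V_\gamma\subseteq V^{Cd}$ for a fixed finite-dimensional space $V\subset\kk$. Thus $V_\gamma\subseteq H^0(Z,dB)$ for a fixed projective model $Z$ of $\C(V)$ and a fixed very ample divisor $B$.

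Ratios of elements of $V_\gamma$ lie in $\kappa_0$. So the rational map defined by $V_\gamma$ has image of dimension $m'\leq m$. This image is linearly non-degenerate and has degree at most $d^{m'}B^{\dim Z}$. Therefore $\dim V_\gamma\leq d^{m'}B^{\dim Z}+m'=O(d^m)$. We conclude that $n\leq r+m$, which proves Step 1.

\emph{Step 2: convergence.} By Step 1, there are $y_i,z_a\in K$ which make the chart for $<_{s'}$ full for all $s'<s$ near $s$, with leading terms independent of $s'$. For such an $s'$, change coordinates to make $z_1,z_2$ monomials. The new element $\varphi'$ is a constant multiple of $z_1z_2/\{z_1,z_2\}$.

We apply Remark \ref{rem:support} to the generators of $R$, to $f$, to $\varphi'$ and to the $g_{ai}$. These are finitely many elements of $K$, independent of $s'$. Their images under $\iota_0$ are roots of finitely many polynomials, also independent of $s'$. By Lemma \ref{lem:tame}, these polynomials split over the tame series for $<_s$. The supports of all their roots are described by finitely many vectors, namely the leading exponents and the generators of the monoids.

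Take $s'$ so close to $s$ that $v_{s'}$ and $v_s$ have the same sign on each of these vectors. This is possible because $s$ is irrational. The same series are then the roots in the Hahn field for $<_{s'}$. In particular, $\iota_0(g_{ai})\in\mm$. By Remark \ref{rem:support}, the generators of $R$, as well as $f$ and $\varphi'$, are monomials times elements of $1+\mm$ in the new coordinates. Lemma \ref{lem:extension} shows that $R$ converges near $s$.

No break occurs at an irrational point. So the right slopes at $s$ equal the left slopes, and they are non-negative. They are not all zero, since $r=2$.
\end{proof}

\section{Proof of Main Theorem}

We prove the Main Theorem and its corollaries in \S\ref{subsec:proof}. The two elementary facts about graded rings used above are proved in \S\ref{subsec:auxiliary}.

\subsection{Non-dicriticality}\label{subsec:proof}

\begin{proof}[Proof of Main Theorem]
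Replace $X$ by an affine neighbourhood of the generic point of $c_X(E)$ on which $K_\F$ is torsion, and let $X'\to X$ be the index one cover. It is finite and \'etale in codimension one. Let $E'$ be a divisor over $X'$ lying above a divisor $E''$ over $X$, with ramification index $e$. By the Riemann--Hurwitz formula for foliations \cite[Proposition 2.9]{CS26}, $E'$ is non-invariant if and only if $E''$ is, and in that case $A(E')=eA(E'')$. So the hypothesis passes to $X'$. Both conclusions descend along the finite map. We may therefore use the standing assumptions of \S\S\ref{sec:wronskians}--\ref{sec:continuation}, including \eqref{H}.

Suppose that (1) fails. Then we are in the situation of \S\ref{sec:continuation}. Let $s_0$ be the supremum of those $s\geq0$ such that $R$ converges on $(0,s)$ with all slopes non-negative. We claim that $s_0=\infty$.

Suppose that $s_0$ is finite. Then $R$ converges on $(0,s_0+\epsilon)$ for some $\epsilon>0$, all right slopes at $s_0$ are non-negative, and some $x\in R$ has positive right slope. For $s_0>0$, this follows from Propositions \ref{prop:rational} and \ref{prop:irrational}. For $s_0=0$, it holds because $\iota$ takes tame values and $w_0$ is an exit.

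Choose a rational $s\in(s_0,s_0+\epsilon)$ such that $x$, and fixed generators of $R$ and of $\pp$, have no break in $(s_0,s]$. Then $v_s$ is non-negative on $R$ and positive on $\pp$, and $x$ has positive slope at $s$. By Proposition \ref{prop:rational}, all right slopes at $s$ are non-negative. By concavity, so are all slopes on $(0,s)$. This contradicts the definition of $s_0$ and proves the claim.

Every exponent $\gamma$ of every element of $\iota(R)$ now satisfies $v_s(\gamma)\geq0$ for all $s>0$. Hence $j(\gamma)\geq0$. Choose a basis $t,u$ of the group of monomials $\chi^\gamma$ with $j(t)=1$, $j(u)=0$ and $v_1(u)>0$. Convergence at $s=1$ gives
\[
\iota(R)\subset\kk((u))[[t]].
\]
By \eqref{eq:line}, $\varphi=c\chi^\alpha(1+\rho)$ lies in the same ring and $\ord_t\varphi=0$. As in \S\ref{subsec:normal}, the series define a non-degenerate chart. The frame identity shows that every bracket of two elements of $R$ is divisible by $t$. Some bracket is non-zero, so $\ord_t$ is non-trivial on $K$. Lemma \ref{lem:divisor} now gives a non-invariant divisor over $X$ with $A\leq0$. This contradicts \eqref{H} and proves (1).

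By (1), Lemma \ref{lem:contracted} and Proposition \ref{prop:algebraic}, $\kappa$ is the algebraic closure of $k_0$ in $\C(E)$. So the components of the general fibres of $E\to c_X(E)$ are closures of leaves of $\F_E$. They are rational by Lemma \ref{lem:boundary}. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary A]
By the Main Theorem, some non-invariant divisor has discrepancy at most $-1$. It is exceptional, and log canonicity forces equality.
\end{proof}

\begin{proof}[Proof of Corollary B]
Write $K_{\mathscr G}=\pi^*K_\F+B$ with $B$ exceptional. As $-B$ is $\pi$-nef, $B$ is effective by the negativity lemma \cite[Lemma 3.39]{KM}. Hence $\F$ is canonical, and the Main Theorem applies.
\end{proof}

\subsection{Auxiliary Results}\label{subsec:auxiliary}

Here $\kk$ is any algebraically closed field of characteristic zero. A graded algebra $\bigoplus V_kt^k$ with $V_k\subset\kk(u)$ is \emph{birational} if every element of $\kk(u)$ is a ratio of two elements of some $V_k$.

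\begin{lemma}\label{lem:series}
Let $V$ be a graded $\kk$-subalgebra of $\bigoplus_{k\geq0}H^0(\PP^1,kD)$, with $V_k\neq0$ for $k\gg0$. For $w\in\PP^1$, let $\sigma_w$ be the infimum of the normalised orders $\ord_w(f)/k$, where $0\neq f\in V_k$ and $k>0$. Put $\ell=-\sum\sigma_w$.
\begin{enumerate}
\item If $V$ is birational, then $\dim V_k=\ell k+o(k)$, and the normalised orders at any point $w$ are dense in $[\sigma_w,\sigma_w+\ell]$.
\item Otherwise, $\dim V_k\leq\ell k/2+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_k=-\sum_w\min_{f\in V_k}\ord_wf$ be the degree of the moving part of $V_k$. Then $\dim V_k\leq d_k+1\leq\ell k+1$. The ratios of elements of equal degree form a field. If it is a proper subfield of $\kk(u)$, then the moving parts are trivial or pulled back by a map of degree at least two. This gives (2).

Suppose that $V$ is birational. The pairs $(k,\ord_wf)$ form a semigroup which generates $\Z^2$ and has $\dim V_k$ elements in degree $k$. By the approximation theorem, the normalised orders are dense in an interval $[\sigma_w,\sigma_w+\ell']$, and $\dim V_k=\ell'k+o(k)$. In particular, $\ell'\leq\ell$.

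If $V_k$ defines a birational map, its image has degree $d_k$. So $\dim V_{kl}\geq d_kl+O(1)$ as $l\to\infty$, and $\ell'\geq d_k/k$. For sufficiently divisible $k$, only a fixed finite set of points contributes to $d_k$. Hence $d_k/k\to\ell$ along factorials, and $\ell'=\ell$.
\end{proof}

\begin{lemma}\label{lem:conductor}
Let $G\subseteq\kk[t^{\pm1},u^{\pm1}]$ be a birational subalgebra, graded by the degree in $t$ and non-zero in all large degrees. Suppose that $G$ contains a monomial $\bar f$ of positive degree, together with its inverse. Suppose also that $G$ is stable under a nowhere vanishing vector field $\partial$ on the torus with $\partial\bar f=0$. Then there is a monomial $F$ with $F,Ft,Fu\in G$.
\end{lemma}

\begin{proof}
All graded pieces $G_k$ are non-zero, so $G_0$ has fraction field $\kk(u)$. As a subalgebra of $\kk[u^{\pm1}]$, it is finitely generated. Multiplication by a non-zero element of $G_{-k}$ identifies $G_k$ with an ideal of $G_0$. Since $\bar f$ is invertible, $G$ is finitely generated.

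Let $\tilde G\subseteq\kk[t^{\pm1},u^{\pm1}]$ be the normalisation of $G$. The normalisation of $G_0$ contains $u$ or $u^{-1}$; call this element $x$. Since $\bar f^{\pm1}\in G$, the elements $t^{\pm1}$ are integral over $\tilde G[1/x]$. So $\tilde G[1/x]=\kk[t^{\pm1},u^{\pm1}]$.

In characteristic zero, derivations of a Noetherian domain preserve its normalisation \cite{Seidenberg}. Hence the conductor of $G\subseteq\tilde G$ is a non-zero ideal stable under $\partial$ and $t\partial_t$. These two vector fields span the tangent space at every point of the torus, because $t\partial_t\bar f$ vanishes nowhere. So the conductor generates the unit ideal of $\tilde G[1/x]$, and it contains a power of $x$. We take $F=x^l$ with $l\gg0$.
\end{proof}

\begin{thebibliography}{CS26}

\bibitem[AD13]{AD} C.~Araujo and S.~Druel, \emph{On Fano foliations}, Adv. Math. \textbf{238} (2013), 70--118.

\bibitem[BS26]{BS} A.~Belotto da Silva and C.~Spicer, \emph{On log canonical locally free foliations: local characterisation and relative resolution}, arXiv:2612.13506.

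\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.

\bibitem[Bos01]{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem[Can04]{Cano} F.~Cano, \emph{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. \textbf{160} (2004), 907--1011.

\bibitem[CS21]{CS21} P.~Cascini and C.~Spicer, \emph{MMP for co-rank one foliations on threefolds}, Invent. Math. \textbf{225} (2021), 603--690.

\bibitem[CS23]{CS23} P.~Cascini and C.~Spicer, \emph{Foliation adjunction}, arXiv:2309.10697.

\bibitem[CS26]{CS26} P.~Cascini and C.~Spicer, \emph{Recent progress on the Minimal Model Program for foliations}, arXiv:2604.09027.

\bibitem[CC23]{CC} C.-W.~Chang and Y.-A.~Chen, \emph{On toric and toroidal foliations}, arXiv:2308.05053.

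\bibitem[Ete21]{Etesse} A.~Etesse, \emph{Geometric generalized Wronskians. Applications in intermediate hyperbolicity and foliation theory}, arXiv:2108.02993.

\bibitem[Hoe06]{vdH} J.~van der Hoeven, \emph{Transseries and Real Differential Algebra}, Lecture Notes in Math. 1888, Springer, 2006.

\bibitem[KK12]{KK} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012), 925--978.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[MP13]{MP} M.~McQuillan and D.~Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. \textbf{95} (2013), 279--319.

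\bibitem[Neu49]{Neumann} B.~H.~Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. \textbf{66} (1949), 202--252.

\bibitem[Sei66]{Seidenberg} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\end{thebibliography}

\end{document}
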